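\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{S}}

\begin{document}

\title[The structure of breaking waves]
{On the structure of breaking waves for the Camassa-Holm and the
generalized periodic Camassa-Holm equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subject of this paper is the admissible (vanishing viscosity) weak solution of the generalized periodic Camassa-Holm equation, and of the Camassa-Holm equation on the circle or the line, after its waves have broken. It is shown for every smooth initial profile that, outside a closed set of times of measure zero, the solution is $C^\infty$ except on finitely many smooth curves. Along each curve it has a cusp of exponent $2/3$ and loses energy according to a cubic law. The curves are counted by the initial momentum. If this changes sign finitely often, then each change from positive to negative produces exactly one curve, and there are no others. The curves may merge, but they never end. For the generalized periodic equation, the rate at which breaking removes momentum of the minority sign is estimated, and the permanent waves which stay bounded in $H^3$ are characterized.
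\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the initial-value problem
\begin{equation}\label{e1.1}
\begin{cases}
m_t+um_x+2u_xm+2\kappa u_x=0,\quad m=Au, & t>0,\ x\in\Omega,\\
u(0,x)=u_0(x), & x\in\Omega,
\end{cases}
\end{equation}
with $\kappa\in\R$, in the following two cases.
\begin{itemize}
\item[($\mu$)] $\Omega=\T=\R/\mathbb{Z}$ and $A=\mu-\partial_x^2$, where $\mu(u)=\int_\T u\,dx$.
\item[(CH)] $\Omega=\T$ or $\Omega=\R$, and $A=1-\partial_x^2$.
\end{itemize}
The first is the generalized periodic Camassa-Holm ($\mu$-CH) equation of Khesin, Lenells and Misio{\l}ek \cite{khe}, which contains the Hunter-Saxton equation \cite{hun}. The second is the Camassa-Holm equation of shallow water theory \cite{cam,fuc}. On the circle the mean $\mu_0=\mu(u)$ is conserved. To treat the two cases together, we set $\sigma=\mu_0+\kappa$ in case ($\mu$) and define
\[
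\begin{array}{llll}
a=0, & w=\sigma, & g(u)=2\sigma u & \text{in case ($\mu$)},\\
a=1, & w=u+\kappa, & g(u)=(u+\kappa)^2 & \text{in case (CH)}.
\end{array}
\]
The problem then takes the hyperbolic-elliptic form
\begin{equation}\label{e1.2}
u_t+uu_x+P_x=0,\qquad AP=\tfrac12u_x^2+g(u),\qquad u(0)=u_0 .
\end{equation}
We refer to
\[
y=m+\kappa=w-u_{xx}
\]
as the momentum, and we write $y_0$ for its initial value.

Smooth data give smooth solutions for a short time \cite{khe,len,mis,rod}, and these conserve the energy $E(u)=\int_\Omega(au^2+u_x^2)\,dx$. Such a solution can cease to exist only by wave breaking, in which $u$ stays bounded and $u_x$ tends to $-\infty$. Sufficient conditions for breaking were found by Constantin and Escher \cite{ce} and by Brandolese \cite{bra} in case (CH), and by Gui, Liu and Zhu \cite{glz} in case ($\mu$). The exact condition is due to McKean \cite{mck1,mck2}: the wave breaks if and only if some positive momentum lies to the left of some negative momentum. Further proofs and extensions are given in \cite{jnz,lly}, and the $\mu$-CH version was proved by Preston \cite{pre}. All of these results stop at the first breaking time. Beyond that time one works with the following class.

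\begin{defi}\label{d1.1}
Let $u_0\in H^1(\Omega)$. A function $u\in C([0,\infty)\times\Omega)\cap L^\infty(\R^+;H^1(\Omega))$ is an admissible weak solution of \eqref{e1.1} if it satisfies \eqref{e1.2} in the sense of distributions, and if for some constant $C$ and all $t>0$
\[
E(u(t))\le E(u_0),\qquad u_x(t,\cdot)\le C(1+1/t).
\]
\end{defi}

Admissible weak solutions were obtained as vanishing viscosity limits by Xin and Zhang \cite{xz} for the Camassa-Holm equation on the line (see also \cite{chk}), and by Gui, Liu and Zhu \cite{glz} for the $\mu$-CH equation. Lagrangian constructions are given in \cite{bc,hr}, and uniqueness on the line is proved in \cite{jam,gru}. We do not reprove existence here. The theorems below apply to any admissible weak solution.

It is natural to ask what this solution looks like. The constructions in \cite{xz,glz} give the bounds of Definition \ref{d1.1} and $u_x\in L^p_{loc}$ for $p<3$. They do not say whether the solution is smooth anywhere after breaking, or where the energy is lost. For convex scalar conservation laws the corresponding question is answered by Schaeffer's theorem \cite{sch} on piecewise smoothness for generic data. For \emph{conservative} solutions, generic piecewise smoothness was proved by Bressan and Chen \cite{bch} for a variational wave equation and by Li and Zhang \cite{lz} for equations of Camassa-Holm type. Their arguments apply transversality to a smooth Lagrangian system, whereas the Lagrangian system for admissible solutions has a discontinuous right-hand side. The profile of the first singularity and the formation of cusps from it are studied in \cite{kky,kk}. To our knowledge, it has not been known whether admissible weak solutions are piecewise smooth, even for generic data, apart from explicitly solvable cases such as the Hunter-Saxton equation \cite{daf}.

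We answer this question globally in time, for every smooth initial profile.
\begin{itemize}
\item Outside a closed set of times of measure zero, the solution is $C^\infty$ except on finitely many smooth curves. It has a cusp of exponent $2/3$ on each of them, and the energy is lost there according to a cubic law. A wave that has broken once is singular, and keeps losing energy, at all later times (Theorem \ref{t4.1}).
\item Every change of sign of $y_0$ from positive to negative leads to breaking, whatever has already broken elsewhere (Theorem \ref{t3.2}). If there are finitely many changes of sign, then each change from positive to negative produces exactly one singular curve, and there are no others. The curves may merge, but they never end (Theorem \ref{t4.2}).
\item For the $\mu$-CH equation with $\sigma\ne0$, momentum of the sign opposite to $\sigma$ is removed at a rate $1/t$ (Theorem \ref{t5.1}). A permanent wave stays bounded in $H^3$ if and only if its momentum has no zero (Theorem \ref{t5.2}).
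\end{itemize}
The results concern smooth data. We obtain no formula for the times at which the curves are born or merge, and we do not identify the limit of the solution as $t\to\infty$.

The proofs are organized around the time $T(\xi)$ at which the particle starting from $\xi$ is absorbed by a singularity. We use the Hill equation for the square root of the Jacobian of the flow, together with a Wronskian identity, which McKean \cite{mck1} and Preston \cite{pre} used up to the first breaking time. The main observation is that, for the admissible solution, this identity holds along each particle path up to its own absorption, although the nonlocal terms are by then singular. It shows that $T$ is of class $C^1$ and that its critical points are the zeros of $y_0$.

Section 2 contains the Lagrangian description of admissible weak solutions and an auxiliary inequality. The function $T$ is studied in Section 3, and the structure theorems are proved in Section 4. Section 5 deals with the $\mu$-CH equation for large times.

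\medskip
\noindent{\it Notations}. Functions on $\T$ are identified with periodic functions on $\R$. In that case points and intervals are counted modulo $1$, and integrals over $\Omega$ are taken over one period. We write $H^\infty=\bigcap_sH^s(\Omega)$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Preliminaries}

Define
\[
F=\sigma(u-\mu_0)-\frac14\int_\T u_x^2\,dx\ \text{ in case ($\mu$)},\qquad F=\frac12(w^2-P)\ \text{ in case (CH)}.
\]
In both cases the elliptic equation in \eqref{e1.2} gives
\begin{equation}\label{e2.1}
P_{xx}=-\tfrac12u_x^2-2F,\qquad F_x=wu_x-\tfrac a2P_x .
\end{equation}
If $u$ is continuous and bounded in $H^1$, then $u(t)\in H^1$ for every $t$. The functions $u$, $P_x$ and $F$ are then bounded in terms of $\kappa$ and the $H^1$ bound.

Suppose in addition that $u_x$ is bounded above. Then the problem
\[
q_t=u(t,q),\qquad q(0,\xi)=\xi
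\]
has a unique solution for $t\ge0$, and $q(t,\cdot)$ is a nondecreasing Lipschitz map of $\R$ onto itself. We write
\[
U=u(t,q),\qquad Q=P_x(t,q),\qquad \hat F=F(t,q),\qquad \hat w=w(t,q).
\]
Let $Z(t,\xi)$ solve the linear equation
\begin{equation}\label{e2.2}
Z_{tt}=\hat FZ,\qquad Z(0,\xi)=1,\qquad Z_t(0,\xi)=\tfrac12u_0'(\xi),
\end{equation}
and let $T(\xi)\in(0,\infty]$ be its first zero. We call $T(\xi)$ the \emph{absorption time} of the particle $\xi$. If it is finite, we put $\nu(\xi)=Z_t(T(\xi),\xi)$, which is negative. Finally, set
\[
(X,V)=(Z,Z_t)\ \text{ for } t<T(\xi),\qquad (X,V)=(0,0)\ \text{ for } t\ge T(\xi).
\]
The next lemma says that $u$ obeys the Lagrangian rule of Bressan and Constantin \cite{bc}, under which a particle is frozen once its Jacobian vanishes.

\begin{lem}\label{l2.1}
Let $u$ be a continuous weak solution of \eqref{e1.2} which is bounded in $H^1$, and let $u_x$ be bounded above. Then $U_t=-Q$, and for every $t$ and almost every $\xi$
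\begin{equation}\label{e2.3}
q_\xi=X^2,\qquad U_\xi=2XV,\qquad u_x(t,q)^2q_\xi=4V^2 .
\end{equation}
Moreover,
\begin{equation}\label{e2.4}
E(u(t))=E(u_0)-4\int_{\{T\le t\}}\nu(\xi)^2\,d\xi .
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from an argument of Dafermos \cite{daf}. Let $\gamma=q(\cdot,\xi)$. Integration of \eqref{e1.2} over $\gamma(t)<x<\gamma(t)+\varepsilon$ gives
\[
\frac d{dt}\,\frac1\varepsilon\int_\gamma^{\gamma+\varepsilon}u\,dx
=-\frac1{2\varepsilon}\big(u(t,\gamma+\varepsilon)-u(t,\gamma)\big)^2-\frac1\varepsilon\int_\gamma^{\gamma+\varepsilon}P_x\,dx .
\]
The first term on the right is at most $\int_\gamma^{\gamma+\varepsilon}u_x^2\,dx$ in absolute value, so it tends to zero boundedly as $\varepsilon\to0$. Hence $U_t=-Q$.

Put $\rho=q_\xi$. Since $q(t,\cdot)$ is monotone and Lipschitz, the chain rule applies to its composition with an absolutely continuous function, any product with $\rho$ being read as zero where $\rho=0$. By \eqref{e2.1},
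\[
U_\xi=u_x(t,q)\rho,\qquad Q_\xi=-\big(\tfrac12u_x(t,q)^2+2\hat F\big)\rho ,
\]
and both functions are locally integrable in $(t,\xi)$. Now differentiate $q=\xi+\int_0^tU$ and $U=u_0-\int_0^tQ$ in $\xi$. For almost every $\xi$ we find $\rho(\cdot,\xi)\in W^{2,1}_{loc}$, with $\rho(0)=1$, $\rho_t(0)=u_0'$ and
\[
\rho_t=u_x(t,q)\rho,\qquad \rho_{tt}=\big(\tfrac12u_x(t,q)^2+2\hat F\big)\rho .
\]
As long as $\rho>0$, it follows that $\sqrt\rho$ solves \eqref{e2.2}. Since $\rho_t\le C\rho$, the function $\rho$ vanishes identically after its first zero. Thus $\rho=X^2$, and \eqref{e2.3} follows.

By \eqref{e2.3}, $E(u(t))=\int e\,d\xi$ with $e=4V^2+aU^2X^2$. For fixed $\xi$, the function $e$ drops from $4\nu^2$ to $0$ at $t=T(\xi)$, and is otherwise absolutely continuous. The integral in $\xi$ of its pointwise time derivative is
\[
\int\big(8\hat FXV-2aUQX^2+2aU^2XV\big)d\xi=\int_\Omega\big(4Fu_x-2auP_x+au^2u_x\big)dx .
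\]
In both cases the last integrand is an exact derivative, and its integral is zero. This proves \eqref{e2.4}.
\end{proof}

The nonlocal terms can now be written in the variable $\xi$. Put $f=2V^2+g(U)X^2$. In case ($\mu$) the Green function of $A$ is $\frac12x(x-1)+\frac{13}{12}$ on $[0,1]$, and therefore
\begin{equation}\label{e2.5}
\hat F=\sigma(U-\mu_0)-\int_0^1V^2d\xi,\qquad
Q(\xi)=\int_\xi^{\xi+1}\Big(\frac12-q(\xi')+q(\xi)\Big)f(\xi')\,d\xi' .
\end{equation}
In case (CH),
\begin{equation}\label{e2.6}
\begin{split}
\hat F(\xi)&=\frac12\hat w^2-\frac14\int_\R e^{-|q(\xi)-q(\xi')|}f(\xi')\,d\xi',\\
Q(\xi)&=-\frac12\int_\R\operatorname{sgn}(\xi-\xi')\,e^{-|q(\xi)-q(\xi')|}f(\xi')\,d\xi' .
\end{split}
\end{equation}

Uniqueness on the line is known \cite{jam,gru}. We include a proof which covers all our cases.

\begin{prop}\label{p2.1}
For $u_0\in H^1(\Omega)$ there is at most one admissible weak solution. If $u_0\in H^\infty$, then $u_x$ is bounded above on $[0,\infty)\times\Omega$.
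\end{prop}

\begin{proof}
Let $u_1,u_2$ be as in Lemma \ref{l2.1}, with $H^1$ norms at most $K$, and let $\varepsilon=\|u_1(0)-u_2(0)\|_{H^1}$. We claim that
\begin{equation}\label{e2.7}
\|u_1(t)-u_2(t)\|_{L^\infty}\le C\sqrt\varepsilon\qquad\text{for } 0\le t\le t_0,
\end{equation}
where $C$ and $t_0\le1$ depend only on $K$ and $\kappa$. Denote differences by $\delta$, and put
\begin{gather*}
\Lambda=\int_0^{t_0}\big(\|\delta\hat F\|_{L^\infty}+\|\delta Q\|_{L^\infty}\big)dt,\\
h=1+|\partial_xu_1(0)|+|\partial_xu_2(0)|,\qquad d=|\delta u_x(0)|+h(\varepsilon+\Lambda).
\end{gather*}
On $[0,t_0]$ we have $|\delta U|+|\delta q|\le C(\varepsilon+\Lambda)$, and \eqref{e2.2} gives
\[
|Z_i|+|\partial_tZ_i|\le Ch,\qquad |\delta Z_t|\le Cd,\qquad |\delta Z|\le Ct_0d .
\]
If $t_0$ is small, then $Z_i$ has at most one zero in $[0,t_0]$, and it has none unless $h\ge2$. In particular $X_i=\max(Z_i,0)$. It follows that $|\delta f|\le Chd$, except at those times when exactly one of the two particles has been absorbed.

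Consider the exceptional interval $J$, say $J=[T_1,T_2)\cap[0,t_0]$. There $0<Z_2\le Z_2-Z_1\le Ct_0d$, so by \eqref{e2.2} the oscillation of $V_2$ on $J$ is at most $Ct_0d$. Hence
\[
\int_JV_2^2\,dt\le Ch\int_J|V_2|\,dt\le Ch\Big(\Big|\int_JV_2\,dt\Big|+Ct_0d\Big)\le Ct_0hd .
\]
The integral of $hd$ over any unit interval, and over the whole set $\{h\ge2\}\subset\Omega$, is at most $C(\varepsilon+\Lambda)$. Since $q_i-\xi$ is bounded, \eqref{e2.5} and \eqref{e2.6} now give
\[
\Lambda\le Ct_0(\varepsilon+\Lambda)+C\int_0^{t_0}\sup_{k\in\mathbb Z}\|\delta f\|_{L^1(k,k+1)}\,dt\le Ct_0(\varepsilon+\Lambda).
\]
For small $t_0$ this yields $\Lambda\le\varepsilon$. Then \eqref{e2.7} follows from $|\delta u(t,q_1)|\le|\delta U|+K|\delta q|^{1/2}$.

Now let $u_1,u_2$ be admissible, with the same datum $u_0$. As $s\to0$ we have $u_i(s)\to u_0$ weakly in $H^1$, and hence strongly, by the energy inequality. Apply \eqref{e2.7} from the initial time $s$ and let $s\to0$. This shows that $u_1=u_2$ on $[0,t_0]$, and iteration of \eqref{e2.7} gives $u_1=u_2$ for all time. If $u_0\in H^\infty$, the same argument shows that $u$ agrees with the smooth solution for a short time. Together with Definition \ref{d1.1}, this proves the last assertion.
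\end{proof}

We conclude this section with an application of the test function method \cite{mp}.

\begin{lem}\label{l2.2}
Let $\psi$, $\psi_t$ and $\psi_{t\zeta}$ be continuous on $[0,\tau]\times[0,Y]$, and let $k>0$.

{\rm(i)} If $\psi_{t\zeta}\ge2k\cosh\psi$, then $k\tau Y\le\sqrt2\pi^2$.

{\rm(ii)} If $\psi_{t\zeta}\ge ke^{-\psi}$ and $\int_0^Ye^\psi d\zeta\le K$ for all $t$, then $\tau\le C(k,K,Y)$.
\end{lem}

\begin{proof}
Let $\chi=\sin(\pi t/\tau)\sin(\pi\zeta/Y)$. Then
\[
(\chi^2)_{t\zeta}=4\chi\chi_{t\zeta},\qquad \iint\chi^2=\frac{\tau Y}4,\qquad \iint\chi_{t\zeta}^2=\frac{\pi^4}{4\tau Y}.
\]
Integration by parts gives, for every $\theta>0$,
\[
\iint\chi^2\psi_{t\zeta}=4\iint\psi\chi\chi_{t\zeta}\le\theta\iint\chi^2\psi^2+\frac{\pi^4}{\theta\tau Y}.
\]
For (i), take $\theta=k$ and use $2\cosh\psi\ge2+\psi^2$. For (ii), we may assume $\tau\ge2/k$. Take $\theta=1/\tau$ and use $\psi^2\le e^\psi+e^{-\psi}$ to get
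\[
\frac k2\iint\chi^2e^{-\psi}\le K+\frac{\pi^4}Y .
\]
By the Cauchy-Schwarz inequality, $\iint\chi^2e^{-\psi}\ge(\tau Y/4)^2/(K\tau)$. This bounds $\tau$.
\end{proof}

\section{Wave-breaking mechanism}

From now on $u_0\in H^\infty$, and $u$ is the admissible weak solution. By Proposition \ref{p2.1}, Lemma \ref{l2.1} applies from $t=0$. We first determine how the absorption time depends on the particle.

\begin{thm}\label{t3.1}
The function $T:\R\to(0,\infty]$ is continuous. On the line it tends to $\infty$ as $|\xi|\to\infty$, and on the circle it takes the value $\infty$. Where it is finite it is of class $C^1$, and
\begin{equation}\label{e3.1}
T'(\xi)=-\frac{y_0(\xi)}{2\nu(\xi)^2}.
\end{equation}
Moreover, for $t\le T(\xi)$,
\begin{equation}\label{e3.2}
2\,(ZZ_{t\xi}-Z_tZ_\xi)=\hat wZ^4-y_0 .
\end{equation}
\end{thm}

\begin{proof}
The coefficient $\hat F$ is bounded, and it is continuous in $\xi$ for each $t$. Hence $Z$ and $Z_t$ are continuous in $(t,\xi)$. The zeros of $Z(\cdot,\xi)$ are simple, so $T$ is continuous, and so are $X$ and $XV$. By \eqref{e2.1} and \eqref{e2.3},
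\begin{equation}\label{e3.3}
\hat F_\xi=2\hat wXV-\tfrac a2QX^2 .
\end{equation}
The right-hand side is locally bounded, and it is continuous in $\xi$, also across the absorbed particles. Therefore $Z$ and $Z_t$ have continuous derivatives in $\xi$, and \eqref{e2.2} may be differentiated. Since $\hat w_t=-aQ$, we obtain for $t<T(\xi)$
\[
2\,\partial_t(ZZ_{t\xi}-Z_tZ_\xi)=2Z^2\hat F_\xi=4\hat wZ^3Z_t-aQZ^4=\partial_t(\hat wZ^4).
\]
At $t=0$ both sides of \eqref{e3.2} equal $u_0''$. This proves \eqref{e3.2}. At $t=T(\xi)$ it reads
\begin{equation}\label{e3.4}
2\nu Z_\xi=y_0,
\end{equation}
and \eqref{e3.1} follows from the implicit function theorem.

On the line, $u_0'$ and $\hat F(t,\cdot)$ tend to zero at infinity. Thus $Z\to1$ as $|\xi|\to\infty$, locally uniformly in $t$, and so $T\to\infty$. On the circle $\int_0^1X^2d\xi=1$ for all $t$. Hence $T$ is unbounded, and by compactness it takes the value $\infty$.
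\end{proof}

\begin{rmk}\label{r3.1}
By \eqref{e3.1} and continuity, $T$ is nonincreasing on every interval where $y_0\ge0$ and nondecreasing on every interval where $y_0\le0$. For $t<T(\xi)$ we have $u_x(t,q)=2V/X$, and \eqref{e3.2} becomes
\begin{equation}\label{e3.5}
\partial_t\partial_\xi\log X^2=\partial_\xi\Big(\frac{2V}X\Big)=\hat wX^2-\frac{y_0}{X^2}.
\end{equation}
Equivalently, $y(t,q)\,q_\xi^2=y_0$. Each particle thus obeys the classical transport law for the momentum until it is absorbed.
\end{rmk}

McKean's criterion guarantees breaking somewhere. The following local version places it between any two given points at which $y_0$ is first positive and then negative.

\begin{thm}\label{t3.2}
If $\xi_-<\xi_+$ and $y_0(\xi_-)>0>y_0(\xi_+)$, then $T$ is finite at some point of $[\xi_-,\xi_+]$. Conversely, every component of $\{T<\infty\}$ contains such a pair of points.
\end{thm}

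\begin{proof}
The converse follows from \eqref{e3.1}, because $T\to\infty$ at both ends of a component. For the direct statement, suppose that $T=\infty$ on $[\xi_-,\xi_+]$. We shall use the symmetry
\begin{equation}\label{e3.6}
u(t,x)\mapsto-u(t,-x),\qquad \kappa\mapsto-\kappa,
\end{equation}
which preserves admissibility and replaces $y_0(\xi)$ by $-y_0(-\xi)$.

In case ($\mu$) we may assume by \eqref{e3.6} that $\sigma\ge0$. Choose a subinterval on which $y_0\le-k<0$. By \eqref{e3.5}, the function $\psi=\log X^2$ satisfies $\psi_{t\xi}\ge ke^{-\psi}$ there, and $\int e^\psi d\xi\le1$ for all time. This contradicts Lemma \ref{l2.2}(ii).

In case (CH), set $L=\hat w-2V/X$ and $R=\hat w+2V/X$ for $\xi\in[\xi_-,\xi_+]$. By \eqref{e3.5},
\begin{equation}\label{e3.7}
L_\xi=-LX^2+\frac{y_0}{X^2},\qquad R_\xi=RX^2-\frac{y_0}{X^2}.
\end{equation}
We divide the argument into three steps.

\emph{Step 1.} We use the inequalities of Brandolese \cite{bra}. Since $w^2+\frac12u_x^2\ge\frac12w^2\mp wu_x$, we have
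\[
(P\pm P_x)(x)=\int_0^\infty e^{-z}\big(w^2+\tfrac12u_x^2\big)(x\pm z)\,dz\ge\tfrac12w(x)^2 .
\]
Together with $\hat w_t=-Q$ and $(2V/X)_t=2\hat F-\frac12(2V/X)^2$, this gives
\[
L_t\ge-\tfrac12LR,\qquad R_t\le\tfrac12LR .
\]
Hence each of the inequalities $L>0$ and $R<0$ persists once it holds. If both held, then $p=\sqrt{-LR}$ would satisfy $p_t\ge\frac14(L-R)p\ge\frac12p^2$, which is impossible for all time. So for each particle, either $L\le0$ for all $t$, or $R\ge0$ for all $t$.

\emph{Step 2.} Let $y_0<0$ on $[\eta_0,\eta_2]\subset[\xi_-,\xi_+]$. We claim that $R(t,\eta_0)<0$ for large $t$. Otherwise $R(t,\eta_0)\ge0$ for all $t$, and then $R\ge0$ on $[\eta_0,\eta_2]$ by \eqref{e3.7}. Fix $\eta_1\in(\eta_0,\eta_2)$ and write $q_i=q(t,\eta_i)$. By \eqref{e3.7} and the Cauchy-Schwarz inequality,
\[
R(t,\eta_2)\ge e^{q_2-q_1}\int_{\eta_0}^{\eta_1}e^{q_1-q}\frac{|y_0|}{X^2}\,d\xi\ge e^{q_2-q_1}\Big(\int_{\eta_0}^{\eta_1}\sqrt{|y_0|}\,d\xi\Big)^2,
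\]
where we used $\int_{\eta_0}^{\eta_1}e^{q-q_1}X^2d\xi\le1$. As $R$ is bounded above, $q_2-q_1$ is bounded. On $[\eta_1,\eta_2]$ the function $\psi=\log X^2+q-q_1$ therefore satisfies
\[
\psi_{t\xi}=R_\xi\ge|y_0|e^{-\psi},\qquad \int_{\eta_1}^{\eta_2}e^\psi d\xi=e^{q_2-q_1}-1\le C .
\]
This contradicts Lemma \ref{l2.2}(ii), and the claim is proved. By \eqref{e3.6}, $L>0$ for large $t$ at the right endpoint of any subinterval on which $y_0>0$.

\emph{Step 3.} Choose $\xi_-<\xi_1<\xi_2<\xi_3<\xi_+$ with $y_0>0$ on $[\xi_-,\xi_2]$ and $y_0<0$ on $[\xi_3,\xi_+]$, and now write $q_i=q(t,\xi_i)$. By Steps 1 and 2, for large $t$,
\[
L>0,\ R\ge0\ \text{ at } \xi_1 \text{ and } \xi_2,\qquad L\le0,\ R<0\ \text{ at } \xi_3 .
\]
Since $q_t=\frac12(L+R)-\kappa$, the distance $q_3-q_1$ is eventually decreasing, and so it is bounded. Then \eqref{e3.7} and the Cauchy-Schwarz inequality give
\[
L(t,\xi_2)\ge\int_{\xi_1}^{\xi_2}e^{q-q_2}\frac{y_0}{X^2}\,d\xi\ge\frac1{e^{q_2-q_1}-1}\Big(\int_{\xi_1}^{\xi_2}\sqrt{y_0}\,d\xi\Big)^2\ge c .
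\]
Hence $\frac d{dt}(q_3-q_2)\le-c/2$ for large $t$, which contradicts $q_3\ge q_2$.
\end{proof}

\section{Structure of the global weak solution}

Let $T^*=\min T\in(0,\infty]$, and define
\[
\Sigma_t=q\big(t,\{T\le t\}\big),\qquad \mathcal E=\{T(\xi):\ T(\xi)<\infty,\ y_0(\xi)=0\}.
\]
By Theorem \ref{t3.2}, $T^*$ is finite exactly when $y_0$ is positive at some point to the left of a point where it is negative. We now state the main result.

\begin{thm}\label{t4.1}
Let $u_0\in H^\infty$, and let $u$ be the admissible weak solution of \eqref{e1.1}.

{\rm(i)} For every $t$, the function $u(t,\cdot)$ is $C^\infty$ outside the closed null set $\Sigma_t$, and $u_x(t,x)\to-\infty$ as $x$ tends to a point of $\Sigma_t$ from outside this set. The set $\Sigma_t$ is empty for $t<T^*$ and nonempty for every $t\ge T^*$. The energy is constant on $[0,T^*)$ and strictly decreasing on $[T^*,\infty)$.

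{\rm(ii)} The set $\mathcal E$ is closed and has measure zero. It is finite if the zero set of $y_0$ has finitely many components. On each component $I$ of $(T^*,\infty)\setminus\mathcal E$ there are finitely many disjoint $C^\infty$ curves $\gamma_1,\dots,\gamma_n$ such that
\[
\Sigma_t=\{\gamma_1(t),\dots,\gamma_n(t)\},\qquad \gamma_j'(t)=u(t,\gamma_j(t)),
\]
and $u$ is a $C^\infty$ function of $(t,x)$ on $I\times\Omega$ away from these curves.

{\rm(iii)} For $t\in I$ and small $z\ge0$,
\begin{equation}\label{e4.1}
u\big(t,\gamma_j(t)\pm z^3\big)=u\big(t,\gamma_j(t)\big)\mp z^2c_j^\pm(t,z),
\end{equation}
where the functions $c_j^\pm$ are positive and $C^\infty$ up to $z=0$. Furthermore,
\begin{equation}\label{e4.2}
\frac d{dt}E(u(t))=-\frac49\sum_{j=1}^n\Big(c_j^+(t,0)^3+c_j^-(t,0)^3\Big).
\end{equation}
\end{thm}

\begin{proof}
On the relatively open set $\mathcal L=\{(t,\xi):0\le t<T(\xi)\}$ we have the two systems
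\begin{gather}
q_\xi=X^2,\quad U_\xi=2XV,\quad Q_\xi=-2V^2-2\hat FX^2,\quad \hat F_\xi=2\hat wXV-\tfrac a2QX^2,\label{e4.3}\\
q_t=U,\quad U_t=-Q,\quad X_t=V,\quad V_t=\hat FX .\label{e4.4}
\end{gather}
Here $\hat w-aU$ is constant. Throughout this proof, the values of $X$ and $V$ at $t=T(\xi)$ are understood as limits from $\mathcal L$.

\emph{Step 1: Smoothness in space.} We claim that all $\xi$-derivatives of $X$ and $V$ exist on $\mathcal L$ and extend continuously to $\{t\le T(\xi)\}$. Assume this up to order $l$. By \eqref{e4.3}, the $\xi$-derivatives of $\hat F$ up to order $l+1$ are polynomials in the derivatives already controlled and in $U,Q,\hat F$. The last three functions are bounded, and continuous in $\xi$.

Each point $(t,\xi)\in\mathcal L$ lies in a rectangle $[0,t]\times J\subset\mathcal L$, with $J$ an open interval. We may therefore differentiate \eqref{e2.2} $l+1$ times. The function $W=\partial_\xi^{l+1}X$ solves $W_{tt}=\hat FW+S$ with smooth initial data, where $S$ is bounded on bounded subsets of $\mathcal L$ and continuous in $\xi$. Extend $S$ by zero outside $\mathcal L$. By the continuity of $T$ and dominated convergence, the solution of the extended equation and its time derivative are continuous in $(t,\xi)$. This proves the claim.

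\emph{Step 2: Proof of {\rm(i)}.} The map $q(t,\cdot)$ is $C^1$, and its derivative $X^2$ vanishes exactly on the set $\{T\le t\}$, which is compact in $\Omega$. Hence $\Sigma_t$ is closed and null, and its points correspond one-to-one to the components of $\{T\le t\}$. Elsewhere $q(t,\cdot)$ is a smooth local diffeomorphism by Step 1, so $u(t,\cdot)$ is smooth outside $\Sigma_t$.

Let $q(t,\xi_k)\notin\Sigma_t$ tend to a point of $\Sigma_t$. Any limit point $\xi$ of $(\xi_k)$ satisfies both $T(\xi)\ge t$ and $T(\xi)\le t$. Along the corresponding subsequence $X\to0$ and $V\to\nu(\xi)<0$, so $u_x=2V/X\to-\infty$.

Finally, by Theorem \ref{t3.1}, $T$ takes every value in $[T^*,\infty)$. Thus $\{t_1<T<t_2\}$ is a nonempty open set whenever $T^*\le t_1<t_2$. The statement on the energy follows from \eqref{e2.4}.

\emph{Step 3: The singular curves.} By \eqref{e3.1}, $\mathcal E$ is the set of finite critical values of $T$. It is closed because the sublevel sets of $T$ are compact, and it is null by Sard's theorem for $C^1$ functions of one variable. The function $T$ is constant on each component of $\{y_0=0\}$, which gives the finiteness statement.

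Since $I$ consists of regular values, for $t\in I$ the set $\{T\le t\}$ is the union of a fixed finite number of disjoint intervals $[\xi_j^-(t),\xi_j^+(t)]$. Their endpoints are $C^1$ functions of $t$, and by \eqref{e3.1}
\begin{equation}\label{e4.5}
\frac{d\xi_j^\pm}{dt}=-\frac{2V(t,\xi_j^\pm)^2}{y_0(\xi_j^\pm)},\qquad y_0(\xi_j^-)>0>y_0(\xi_j^+).
\end{equation}
We put $\gamma_j(t)=q(t,\xi_j^\pm(t))$. Then $\gamma_j'=u(t,\gamma_j)$, because $q_\xi=0$ at the endpoints.

\emph{Step 4: Smoothness in time.} Let $D=\{(t,\xi):t\in I,\ t\le T(\xi)\}$. Denote by $\mathcal C^k$ the algebra of functions on $D$ with the following two properties. All derivatives $\partial_t^i\partial_\xi^l$ with $i\le k$ and $l\ge0$ are continuous up to the boundary. The derivatives $\partial_t^i$ with $i\le k$ are bounded uniformly in $\xi$, locally in $t$.

For $t\in I$ the set $\{T=t\}$ is finite. Hence $Q$ and $\hat F$ are continuous on $D$, by \eqref{e2.5}, \eqref{e2.6} and dominated convergence. By Step 1 and \eqref{e4.3}, the six functions $q-\xi$, $U$, $X$, $V$, $Q$, $\hat F$ belong to $\mathcal C^0$.

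Suppose that they belong to $\mathcal C^k$. By \eqref{e4.4}, the first four belong to $\mathcal C^{k+1}$, and then $\xi_j^\pm\in C^{k+1}(I)$ by \eqref{e4.5}. The integrands in \eqref{e2.5} and \eqref{e2.6} vanish on the absorbed intervals. The integrals therefore split into integrals over intervals whose finite endpoints are among $\xi$, $\xi+1$ and the points $\xi_j^\pm(t)$, together with their translates in the periodic case. On each such interval the kernel is a smooth function of $q(\xi)-q(\xi')$, and in case (CH) it decays exponentially. By the Leibniz rule, $\partial_t^iQ$ and $\partial_t^i\hat F$ are continuous and bounded for $i\le k+1$. The mixed derivatives are then continuous by \eqref{e4.3} and induction on $l$. Thus $Q,\hat F\in\mathcal C^{k+1}$.

It follows that all these functions are $C^\infty$ on $D$ up to the boundary, and that $\xi_j^\pm$ and $\gamma_j$ are $C^\infty$. This proves (ii).

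\emph{Step 5: The cusps.} At $\xi=\xi_j^\pm(t)$ we have $X=0$, and $X_\xi=y_0/(2V)\ne0$ by \eqref{e3.4}. Write $\xi=\xi_j^\pm(t)\pm s$ with $s\ge0$. Integration of the first two equations in \eqref{e4.3} gives
\[
q-\gamma_j=\pm s^3\Big(\frac{y_0^2}{12V^2}+s\,r_1(t,s)\Big),\qquad
U-u(t,\gamma_j)=s^2\Big(\frac{y_0}2+s\,r_2(t,s)\Big).
\]
Here $r_1,r_2$ are smooth, and $y_0,V$ are evaluated at the endpoint. Thus $z=|q-\gamma_j|^{1/3}$ is a smooth coordinate near $s=0$, and \eqref{e4.1} holds with
\[
c_j^\pm(t,0)^3=\frac{|y_0|^3}8\Big(\frac{12V^2}{y_0^2}\Big)^2=\frac{18V^4}{|y_0|}.
\]
By \eqref{e2.4} and \eqref{e4.5}, each endpoint contributes $-8V^4/|y_0|$ to the derivative of the energy. This gives \eqref{e4.2}, and completes the proof.
\end{proof}

\begin{rmk}
By \eqref{e4.1}, $u_x\notin L^3(I'\times\Omega)$ for every interval $I'\subset(T^*,\infty)$. The range $p<3$ in the integrability estimates of \cite{xz,glz} is therefore optimal for every smooth profile that breaks.
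\end{rmk}

We next count the singular curves. We say that $y_0$ \emph{changes sign finitely often} if $\Omega$ can be divided into finitely many intervals on which $y_0$ is alternately nonnegative and nonpositive, and on none of which it vanishes identically. Let $\alpha_1<\dots<\alpha_N$ be the dividing points at which $y_0$ passes from positive to negative, and let $\beta_j$ be the dividing point between $\alpha_j$ and $\alpha_{j+1}$. On the line $1\le j\le N-1$ for the points $\beta_j$. On the circle $1\le j\le N$, with $\alpha_{N+1}=\alpha_1+1$.

\begin{thm}\label{t4.2}
Let $u_0\in H^\infty$, and suppose that $y_0$ changes sign finitely often, with $N\ge1$. Put $t_j=T(\alpha_j)$ and $s_j=T(\beta_j)$. Then
\[
t_j<\infty\ \text{ for every } j,\qquad \max(t_j,t_{j+1})<s_j\le\infty,
\]
and on the circle at least one $s_j$ is infinite. For every $t\ge0$,
\[
\Sigma_t=\{q(t,\alpha_j):\ t_j\le t\}.
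\]
The curves $q(\cdot,\alpha_j)$ and $q(\cdot,\alpha_{j+1})$ are of class $C^{1,1}$. They are distinct for $t<s_j$ and coincide for $t\ge s_j$. In particular, the number of singular points at time $t$ is exactly
\begin{equation}\label{e4.6}
\#\{j:t_j\le t\}-\#\{j:s_j\le t\}.
\end{equation}
\end{thm}

\begin{proof}
By Remark \ref{r3.1}, $T$ is nonincreasing on the dividing interval to the left of $\alpha_j$ and nondecreasing on the one to its right. By Theorem \ref{t3.2} it is finite somewhere on their union. Hence $t_j<\infty$.

The function $y_0$ does not vanish identically on $[\alpha_j,\beta_j]$ or on $[\beta_j,\alpha_{j+1}]$. So \eqref{e3.1} gives $s_j>\max(t_j,t_{j+1})$, and $s_j$ is the maximum of $T$ on $[\alpha_j,\alpha_{j+1}]$. On the circle one of these maxima is infinite, by Theorem \ref{t3.1}.

On the line there may be a further dividing interval at either end, with $y_0\le0$ on the left one or $y_0\ge0$ on the right one. There $T\equiv\infty$, by monotonicity and because $T\to\infty$ at infinity. Consequently, in all cases each component of $\{T\le t\}$ contains a point $\alpha_j$, and $\alpha_j$, $\alpha_{j+1}$ lie in the same component exactly when $s_j\le t$.

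The description of $\Sigma_t$ and formula \eqref{e4.6} now follow from Step 2 of the preceding proof. The curves are $C^{1,1}$ because $q_{tt}=-Q$ is bounded.
\end{proof}

\begin{rmk}
On the circle, $y_0$ has only finitely many zeros for an open dense set of smooth data, and for all real analytic data with $y_0\not\equiv0$. For such data the set $\mathcal E$ is finite, and Theorems \ref{t4.1} and \ref{t4.2} describe the solution on all of $[0,\infty)\times\T$ in terms of finitely many curves and finitely many times.
\end{rmk}

\begin{rmk}
Let $\alpha_j$ be a simple zero of $y_0$, and put $b=|y_0'(\alpha_j)|$, $\nu=\nu(\alpha_j)$ and $s=\xi-\alpha_j$. By \eqref{e3.1}, $T(\xi)-t_j\sim bs^2/(4\nu^2)$, so $X(t_j,\xi)\sim bs^2/(4|\nu|)$. Then \eqref{e4.3} gives, at $t=t_j$,
\[
q(\xi)-q(\alpha_j)\sim\frac{b^2s^5}{80\nu^2},\qquad U(\xi)-U(\alpha_j)\sim-\frac{bs^3}6 .
\]
Each such curve thus starts with the exponent $3/5$ found for the first singularity in \cite{kky}. The exponent becomes $2/3$ immediately afterwards.
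\end{rmk}

\begin{rmk}
Both finite and infinite values of $s_j$ occur. If $u_0$ has period $1/N$ and $y_0$ changes sign twice in each period, then all the $s_j$ are equal by uniqueness. They are therefore infinite, and $N$ cusps persist forever.

On the other hand, consider case ($\mu$) with $\sigma=0$. Then $F$ does not depend on $x$, so $T$ is a nondecreasing function of $u_0'(\xi)$. The proof of Theorem \ref{t3.2} now applies to both signs of $y_0=-u_0''$. Together with Remark \ref{r3.1}, it shows that $T$ is finite wherever $u_0''\ne0$, and hence wherever $u_0'<\max u_0'$. So $s_j<\infty$ at each local maximum of $u_0'$ that is not a global one.
\end{rmk}

\section{Large-time behavior for the $\mu$-CH equation}

This section concerns case ($\mu$) with $\sigma=\int_\T y_0\,dx\ne0$. By \eqref{e3.6} it suffices to give the proofs for $\sigma>0$. On an interval where $y_0\ne0$, and for $t<T(\xi)$, we introduce
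\[
d\zeta=\sqrt{|y_0|}\,d\xi=\sqrt{|y|}\,dx,\qquad \phi=\frac12\log\frac{\sigma}{|y(t,q)|}=\log\Big(X^2\sqrt{\sigma/|y_0|}\Big).
\]
Then \eqref{e3.5} becomes
\begin{equation}\label{e5.1}
\phi_{t\zeta}=2\sqrt\sigma\,\sinh\phi\ \text{ where } y_0>0,\qquad
\phi_{t\zeta}=2\sqrt\sigma\,\cosh\phi\ \text{ where } y_0<0 .
\end{equation}
The link with the sinh-Gordon equation goes back to Dai and Pavlov \cite{dp}. We first show that every particle whose momentum has the sign opposite to $\sigma$ is absorbed, and we bound the resulting loss of energy from below.

\begin{thm}\label{t5.1}
Let $u_0\in H^\infty$ and $\sigma\ne0$. For each component $J$ of $\{\sigma y_0<0\}$, put
\[
Y_J(t)=\int_{J\cap\{T>t\}}\sqrt{|y_0|}\,d\xi .
\]
Then $T<\infty$ on $J$, and
\begin{equation}\label{e5.2}
Y_J(t)\le\frac{\sqrt2\,\pi^2}{\sqrt{|\sigma|}\;t}\qquad\text{for all } t>0 .
\end{equation}
Moreover,
\begin{equation}\label{e5.3}
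E(u_0)-\lim_{t\to\infty}E(u(t))\ge\frac{\sqrt{|\sigma|}}{4\sqrt2\,\pi^2}\sum_JY_J(0)^3 .
\end{equation}
\end{thm}

\begin{proof}
By Remark \ref{r3.1}, $T$ is nondecreasing on $J$, so $J\cap\{T>t\}$ is an interval. For each compact subinterval $J'$ of it, apply Lemma \ref{l2.2}(i) to the second equation in \eqref{e5.1} on $[0,t]\times J'$, with $k=\sqrt\sigma$. This gives \eqref{e5.2}. If $T$ were infinite at a point of $J$, it would be infinite to the right of that point in $J$, and $Y_J(t)$ could not tend to zero.

Let $Y=Y_J(0)$, and let $J_1$ be the left half of $J$ with respect to $d\zeta$. By \eqref{e5.2} and the monotonicity of $T$, we have $T\le\tau:=2\sqrt2\pi^2/(\sqrt\sigma\,Y)$ on $J_1$. By \eqref{e3.1} and the Cauchy-Schwarz inequality,
\[
\frac{Y^2}4=\Big(\int_{J_1}\sqrt{2\nu^2T'}\,d\xi\Big)^2\le2\tau\int_{J_1}\nu^2d\xi .
\]
Hence $4\int_J\nu^2d\xi\ge Y^2/(2\tau)$. Summing over $J$ and using \eqref{e2.4}, we obtain \eqref{e5.3}.
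\end{proof}

If $y_0$ does not change sign, then the solution is a permanent wave, that is, it is smooth for all time \cite{khe,glz}. Our last result shows that a zero of $y_0$ still causes a loss of regularity, now in infinite time.

\begin{thm}\label{t5.2}
Let $u_0\in H^\infty$ and $\sigma\ne0$, and suppose that $y_0$ does not change sign.

{\rm(i)} If $y_0$ has no zero, then $\sup_{t\ge0}\|u(t)\|_{H^3}<\infty$.

{\rm(ii)} If $y_0$ has a zero, then for all sufficiently large $t$
\[
\sup_{0\le t'\le t}\|u_{xxx}(t')\|_{L^2}^2\ge10^{-3}|\sigma|^3\,t .
\]
\end{thm}

\begin{proof}
By Theorem \ref{t3.2}, $T\equiv\infty$.

(i) The first equation in \eqref{e5.1} holds on the whole circle, and it shows that $\int\phi_\zeta^2\,d\zeta$ is conserved. Since $\int_\T y\,dx=\sigma$, the function $\phi(t,\cdot)$ has a zero. Hence $\phi$ is bounded, and so is $y$. Then
\[
\|u_{xxx}\|_{L^2}^2=\int_\T y_x^2\,dx=4\int y^{5/2}\phi_\zeta^2\,d\zeta\le C .
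\]

(ii) Let $\xi_0$ be the left endpoint of a component of $\{y_0>0\}$, and measure $\zeta$ from $\xi_0$. Take $t$ so large that $Y=30/(\sqrt\sigma\,t)$ is less than the $\zeta$-length of this component.

Suppose that $y\le\sigma/3$ for $0<\zeta\le Y$ and at all times in $[0,t]$. Then $\tanh\phi\ge\frac12$ there, and \eqref{e5.1} gives $\phi_{t\zeta}\ge\sqrt\sigma\cosh\phi$. Lemma \ref{l2.2}(i), applied on $\varepsilon\le\zeta\le Y$ with $k=\sqrt\sigma/2$, yields $15\le\sqrt2\pi^2$ as $\varepsilon\to0$. This is false.

Hence at some time $t'\le t$ there are points $x_0=q(t',\xi_0)<x_1$ with
\[
y(t',x_0)=0,\qquad y(t',x_1)>\frac\sigma3,\qquad \int_{x_0}^{x_1}\sqrt y\,dx\le Y .
\]
It follows that
\[
\frac45\Big(\frac\sigma3\Big)^{5/4}\le\int_{x_0}^{x_1}y^{1/4}|y_x|\,dx\le Y^{1/2}\|u_{xxx}(t')\|_{L^2}.
\]
Squaring this inequality and inserting the value of $Y$ completes the proof.
\end{proof}

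\end{document}
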